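\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{\sc Theorem}
\newtheorem{cor}{\sc Corollary}
\newtheorem{lem}{\sc Lemma}
\def\C{\mathbb{C}}\def\PP{\mathbb{P}}\def\T{\mathbb{T}}
\def\E{{\mathcal E}}
\def\re{\mathop{\rm Re}}
\def\mean#1{\big\langle #1\big\rangle}
\def\Proof{\noindent{\sc Proof.~}}
\def\Remark{\noindent{\sc Remark.~}}
\def\Done{\quad{\sf q.e.d.}\medskip}
\title{The Deficiency Problem For Non-degenerate Curves Of Lower Order Less Than One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small\begin{quote}{\sc Abstract.} We determine the largest possible
deficiency sum of a linearly non-degenerate holomorphic curve
$\C\to\PP^n$ of lower order $\lambda<1$, with respect to hyperplanes
in general position. It equals $n+1-\sin\pi\lambda$ if
$\frac12<\lambda<1$, and $n$ if $\lambda\le\frac12$. This is the sharp
form of Cartan's defect relation for such curves, and extends Edrei's
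bound of 1973 from $n=1$ to every dimension. We also obtain a lower
bound for the ramification term that does not depend on $n$.
\end{quote}

\medskip\noindent{\sc Keywords.} Holomorphic curve, defect relation,
Wronskian, P\'olya peaks, re-scaling

\medskip\noindent{\sc 2020 MSC.} 30D35, 32H30}

\section{Introduction}\label{S1}

\noindent{\sc Meromorphic functions.} The {\it deficiency problem}
asks for the best upper bound for $\sum_a\delta(a,f)$ in terms of the
lower order $\lambda$ of $f$. For $\lambda<1$ it was solved by
Edrei~\cite{Ed} by means of Baernstein's spread relation~\cite{Ba}.
The answer is $2-K(\lambda)$, where
$$K(\lambda)=1\quad(0\le\lambda\le\tfrac12)\qquad{\rm and}\qquad
K(\lambda)=\sin\pi\lambda\quad(\tfrac12<\lambda<1).$$

\medskip\noindent{\sc Holomorphic curves.} Cartan~\cite{Ca} proved
$\sum_j\delta(H_j,f)\le n+1$ for linearly non-degenerate curves
$f:\C\to\PP^n$ and hyperplanes $H_j$ in general position. For $n\ge2$
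even the possible orders of curves with deficiency sum $n+1$ were
unknown for a long time, see \cite{Er1,Er2}. Recently Eremenko and
Zhang~\cite{EZ1} determined the orders of curves with small
ramification. Their theorem implies $\sum_j\delta(H_j,f)<n+1$ for
curves of order less than one, but does not give the size of the gap.
We prove in Theorem~\ref{THM4} that
\begin{equation}\label{main}
\sum_j\delta(H_j,f)\le n+1-K(\lambda)\qquad(0\le\lambda<1),
\end{equation}
and that equality occurs for every $n$ and $\lambda$.

\medskip\noindent{\sc Definition.} We write $\mean{u}_r$ for the mean
of $u$ over $|z|=r$. A curve is represented by a column vector
$f=(f_0,\dots,f_n)$ of entire functions without common zeros. It is
{\it non-degenerate} if its Wronskian
$$W_f=\det J_f,\qquad J_f=(f,f',\dots,f^{(n)}),$$
does not vanish identically. For a hyperplane $H$, the kernel of a
linear form $L$ of norm one, we set
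$$T(r)=\mean{\log\|f\|}_r-\log\|f(0)\|,\qquad
m(r,H)=\mean{\log(\|f\|/|L(f)|)}_r,$$
$$\delta(H,f)=\liminf_{r\to\infty}\frac{m(r,H)}{T(r)},\qquad
\lambda=\liminf_{r\to\infty}\frac{\log T(r)}{\log r}.$$
The integrated counting function of the zeros of $W_f$ is
$N_1(r)=\mean{\log|W_f|}_r+{\rm const}$. Hyperplanes are in {\it
general position} if any $n+1$ or fewer of their linear forms are
linearly independent. Transcendental curves satisfy $\log r=o(T(r))$.

\medskip\noindent{\sc Remarks and Examples.}
\begin{itemize}
\item For $0<\lambda<1$ the Lindel\"of function
$g(z)=\prod_{k\ge1}(1+zk^{-1/\lambda})$ has order and lower order
$\lambda$, and $\delta(0,g)=1-K(\lambda)$, see \cite{GO}. The curve
\begin{equation}\label{example}
f=(1,z,\dots,z^{n-1},g)
\end{equation}
is non-degenerate and has $T(r)=T(r,g)+O(\log r)$. The coordinate
hyperplanes have deficiencies $1,\dots,1,1-K(\lambda)$, which gives
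equality in (\ref{main}). For $\lambda=0$ take any transcendental
entire $g$ of order zero, as in \cite{EZ1}.

\item The essential range is $\lambda>\frac12$. The spread relation
has been extended beyond meromorphic functions, and Yang~\cite{Ya}
obtained from it deficiency bounds for algebroid functions that are
sharp for $\lambda\le\frac12$. But it takes no account of
non-degeneracy, without which (\ref{main}) is false for $n\ge2$ and
$\lambda>\frac12$. To see this, regard $g$ as a map into a line of
$\PP^n$, and pass $n$ generic hyperplanes through each of the points
$0$ and $\infty$.

\item By Cartan's theorem, (\ref{main}) would follow from
$\limsup N_1(r)/T(r)\ge K(\lambda)$, at least for finite order. That
inequality is false. For $0<\lambda<\frac12$ the entire functions
constructed in \cite{EZ2} satisfy $m(r,g/g')\ge cT(r,g)$ with $c>0$,
hence $N(r,1/g')\le(1-c+o(1))T(r,g)$. Theorem~\ref{THM5} gives a
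valid lower bound.

\item Our algebraic tool is a theorem of Karp and Purbhoo~\cite{KP}.
The idea of using it to estimate a curve by its Wronskian, together
with polynomial approximation and re-scaling at P\'olya peaks, is due
to Eremenko and Zhang~\cite{EZ1}. The final comparison with a product
having negative zeros follows Edrei and Fuchs~\cite{EF}. The sharp
constant comes from an estimate at several points simultaneously
(Theorem~\ref{THM1}) and from a suitable pairing of the points of a
circle (Lemma~\ref{LEM1}, whose proof is postponed to
section~\ref{S5}).
\end{itemize}

\section{Polynomial Curves}\label{S2}

In this section $p$ is a vector of $n+1$ linearly independent
polynomials of degree at most $M$; common zeros are allowed. We write
$J=J_p$ and
$$W(z)=W_p(z)=c\prod_{i=1}^N(z-\zeta_i),\qquad N\le(n+1)M.$$

\begin{thm}\label{THM1} For all $x_0,\dots,x_n\in\C$ we have
$$\big|\det\big(p(x_0),\dots,p(x_n)\big)\big|\le
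\frac{|c|}{0!\,1!\cdots n!}\prod_{j<k}|x_k-x_j|\,
\prod_{i=1}^N\max_{0\le k\le n}|x_k-\zeta_i|.$$
\end{thm}

\Proof For a partition $\nu=(\nu_1\ge\dots\ge\nu_{n+1}\ge0)$ set
$$\Delta^\nu=\det\big(p^{(\nu_{n+1})}(0),p^{(\nu_n+1)}(0),\dots,
p^{(\nu_1+n)}(0)\big),\qquad h_\nu=\prod_{j=1}^{n+1}(\nu_j+n+1-j)!.$$
Let $s_\nu$ be the Schur polynomial. The Cauchy--Binet formula gives
$$\Psi(x):=\frac{\det(p(x_0),\dots,p(x_n))}{\prod_{j<k}(x_k-x_j)}
=\sum_\nu\frac{\Delta^\nu}{h_\nu}s_\nu(x),$$
and $\Psi(z,\dots,z)=W(z)/h_\emptyset$. If $N=0$, the components of
$p$ have degree at most $n$ and $\Psi$ is constant. So let $N\ge1$.

In the group algebra of the symmetric group $S_N$ consider
$$b^\nu=\sum_{X\subset\{1,\dots,N\},\ |X|=|\nu|}\
\prod_{i\notin X}(-\zeta_i)\sum_{\omega\in S_X}\chi^\nu(\omega)\,\omega,$$
where $\chi^\nu$ is the irreducible character belonging to $\nu$. We
use the following part of \cite[Theorem 1.3(v)]{KP}; the $\zeta_i$
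need not be distinct.

\begin{quote}{\it There exist $c'\ne0$ and a vector $v\ne0$ in an
irreducible representation of $S_N$, indexed by a partition with at
most $n+1$ parts, such that $b^\nu v=c'\Delta^\nu v$ for all $\nu$.}
\end{quote}

By Schur--Weyl duality we may regard $v$ as a unit vector in
$(\C^{n+1})^{\otimes N}$. Let $D={\rm diag}(x_0,\dots,x_n)$, and let
$dU$ be the Haar probability measure on the unitary group. The
operator $\int(UDU^*)^{\otimes m}dU$ commutes with the unitary group
and with $S_m$. On the component of type $\nu$ it is therefore a
scalar, and taking traces shows that this scalar is
$s_\nu(x)/s_\nu(1,\dots,1)$. The projection onto that component is
$\frac{\chi^\nu(1)}{m!}\sum_\omega\chi^\nu(\omega)\omega$, and
$s_\nu(1,\dots,1)=\frac{\chi^\nu(1)}{m!}\,h_\nu/h_\emptyset$ by the
hook-content formula. Hence
$$\int(UDU^*)^{\otimes m}\,dU=\sum_{|\nu|=m}\frac{h_\emptyset}{h_\nu}
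s_\nu(x)\sum_{\omega\in S_m}\chi^\nu(\omega)\,\omega.$$
Expanding the tensor product below according to the set $X$ of places
at which $UDU^*$ is chosen, we obtain
$$\int\Big(\bigotimes_{i=1}^N(UDU^*-\zeta_i)\,v,\ v\Big)\,dU
=\sum_\nu\frac{h_\emptyset}{h_\nu}s_\nu(x)\,(b^\nu v,v)
=c'h_\emptyset\Psi(x).$$
The choice $x_0=\dots=x_n$ shows that $c'=1/c$. Since the matrix
$UDU^*-\zeta_i$ has norm $\max_k|x_k-\zeta_i|$, the assertion
follows.\Done

\noindent{\sc Definition.} Fix $r\ge2$. Let $\T$ be the circle $|z|=r$
and $\sigma$ its arc length, normalised by $\sigma(\T)=1$. For
$\ell(z)=\log|z-\zeta|$ and $0\le\gamma\le\frac12$ we set
$$\ell^\circ=\tfrac12\log(r^2+|\zeta|^2)\quad{\rm and}\quad
\ell^*(\gamma)=\frac1\pi\int_0^{\beta}\log\big|re^{i\theta}+|\zeta|\big|\,d\theta,
\quad\beta=\pi(1-\gamma).$$
Thus $\ell^\circ\ge\ell(0)$ is the median of $\ell$ on $\T$, and
$\ell^*(\gamma)$ is the integral of $\ell$ over the arc of measure
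$1-\gamma$ on which $\ell$ is largest. For $\frac\pi2\le\beta<\pi$ let
$$dP_\beta(t)=\frac{\sin\beta\,dt}{\pi(t^2+2t\cos\beta+1)}\qquad(t>0),$$
and let $P_\pi$ be the unit mass at $t=1$. We need the classical
formulae (see \cite{EF,GO})
\begin{equation}\label{poisson}
\ell^*(\gamma)=\int\log\max\{tr,|\zeta|\}\,dP_\beta(t),\qquad
\int t^\lambda\,dP_\beta(t)=\frac{\sin\beta\lambda}{\sin\pi\lambda}
\le\frac1{K(\lambda)}.
\end{equation}
For $\lambda=0$ the quotient means $\beta/\pi=1-\gamma$, the total
mass of $P_\beta$.

\begin{lem}\label{LEM1} Let $C\subset\T$ be a finite union of arcs with
$\sigma(C)=\gamma<\frac12$, and set $E=\T\setminus C$ and
$d=\frac14-\frac\gamma2$. Starting at $z'\in C$, remove from $E$ in
each of the two directions the first portion of measure $d$. Call the
remaining set $G(z')$; it has measure $\frac12$. Then for every
$\ell(z)=\log|z-\zeta|$,
\begin{multline*}
2\int_C\int_{G(z')}\max\{\ell(z),\ell(z'),\ell^\circ\}\,d\sigma(z)\,d\sigma(z')\\
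+2\int_C\int_{E\setminus G(z')}(\ell(z)-\ell(z'))^+\,d\sigma(z)\,d\sigma(z')
+(1-2\gamma)\mean{\ell}_r\le\ell^*(\gamma).
\end{multline*}
\end{lem}

The sets $G(z')$ do not depend on $\zeta$, so the lemma can be applied
to all zeros of $W$ at once. Now suppose that for some $|z_0|\le1$ both
$J(z_0)$ and $J(z_0)^{-1}$ have norm at most $\Lambda$, and set
$$\E=\log(\Lambda r)+M/\sqrt r\qquad{\rm and}\qquad I(s)=\mean{\log|W|}_s.$$

\begin{thm}\label{THM2} Let $L_1,\dots,L_q$ $(q\ge n+1)$ be linear forms
in general position, and let $X$ run through the subsets of
$\{1,\dots,q\}$ with $n$ elements. Then
\begin{equation}\label{key}
I(r)-\Big\langle\min_X\sum_{j\in X}\log|L_j(p)|\Big\rangle_r
\le\int I(tr)\,dP_\beta(t)+O(\E)
\end{equation}
holds for some $\beta\in[\frac\pi2,\pi]$. Moreover,
\begin{equation}\label{key2}
\mean{\log\|p\|}_r\le\frac1{2\pi}\int_0^{2\pi}
I\Big(\frac r{|1-e^{i\phi}|}\Big)\,d\phi+O(\E).
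\end{equation}
The implied constants depend only on $n$ and the forms $L_j$.
\end{thm}

\Proof Throughout, $z$ and $z'$ lie on $\T$, outside a finite set. The
sign $\preceq$ denotes an inequality that holds after adding to the
right hand side a non-negative function of $z$ whose mean is $O(\E)$.
If $g$ is a polynomial of degree $O(M)$ with zeros $b_i$, then
\begin{equation}\label{error}
\sum_i\log\Big(1+\frac1{|z-b_i|}\Big)\le\sum_i|z-b_i|^{-1/2}\preceq0.
\end{equation}
Cauchy's estimate on the disc of radius one about $z$ therefore gives
\begin{equation}\label{logder}
\log|g^{(k)}(z)|\preceq\log|g(z)|\qquad(0\le k\le n).
\end{equation}

Set $\ell_i(z)=\log|z-\zeta_i|$, and let $\Theta$ be any determinant
whose columns are taken from $J(z)$, $J(z')$ and $J(z_0)$. We apply
Cauchy's estimate with radius one to each variable in
Theorem~\ref{THM1}. With (\ref{error}) and
$|z_0-\zeta|\le(1+2/r)\max\{|z-\zeta|,|\zeta|\}$ this yields
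\begin{equation}\label{theta}
\log|\Theta|\preceq\log|c|+\sum_i\max\{\ell_i(z),\ell_i(z'),\ell_i(0)\}.
\end{equation}
Here $\ell_i(z')$ may be omitted if no column of $J(z')$ is used, and
$\ell_i(0)$ may be omitted if no column of $J(z_0)$ is used.

Let $e_X$ be a unit vector annihilated by the forms $L_j$, $j\in X$.
By general position, $e_X$ and $e_Y$ are linearly independent for
$X\ne Y$. We claim that the functions
$$u_X(z)=-\log\|J(z)^{-1}e_X\|$$
have the following properties:
$$\begin{array}{rl}
{\rm(a)}&\log|W(z)|-\sum_{j\in X}\log|L_j(p(z))|\preceq u_X(z);\\[3pt]
{\rm(b)}&\mean{u_X}_r\le I(r)+O(\E);\\[3pt]
{\rm(c)}&u_X(z)-u_X(z')\preceq\sum_i(\ell_i(z)-\ell_i(z'))^+;\\[3pt]
{\rm(d)}&u_X(z)+u_Y(z')\preceq\log|c|+
\sum_i\max\{\ell_i(z),\ell_i(z'),\ell_i^\circ\}\quad(X\ne Y).
\end{array}$$

By Cramer's rule, the components of $WJ^{-1}e_X$ are determinants
formed from $e_X$ and $n$ columns of $J$. Up to constant factors they
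are the $n\times n$ minors of the matrix $(L_j(p)^{(k)})$, where
$j\in X$ and $0\le k\le n$. So (a) follows from (\ref{logder}).

These components are polynomials of degree $O(M)$, and one of them,
say $g$, satisfies $|g(z_0)|\ge\Lambda^{-n-2}/(n+1)$. From
$|z_0-b|\le(1+1/r)\max\{r,|b|\}$ we get
$\mean{\log|g|}_r\ge\log|g(z_0)|-(\deg g)/r$, which proves (b).

Next, $u_X(z)-u_X(z')\le\log\|J(z')^{-1}J(z)\|$. The entries of this
matrix have the form $\Theta/W(z')$, with columns from $J(z)$ and
$J(z')$ only. Hence (c) follows from (\ref{theta}).

Finally, the exterior product of $J(z_0)^{-1}e_X$ and $J(z_0)^{-1}e_Y$
has norm at least $\Lambda^{-2}\|e_X\wedge e_Y\|$. Thus $e_X$, $e_Y$
and $n-1$ suitable columns of $J(z_0)$ have a determinant of modulus
at least ${\rm const}\cdot\Lambda^{-n-3}$. In this determinant we
express $e_X$ by the columns of $J(z)$ and $e_Y$ by those of $J(z')$.
The coefficients have modulus at most $e^{-u_X(z)}$ and
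$e^{-u_Y(z')}$, respectively, so that (\ref{theta}) implies (d).

By (a), the left hand side of (\ref{key}) is at most
$\mean{u}_r+O(\E)$, where $u=\max_Xu_X$. In view of (\ref{poisson})
and Jensen's formula it suffices to find $\gamma\in[0,\frac12]$ with
\begin{equation}\label{goal}
\mean{u}_r\le(1-\gamma)\log|c|+\sum_i\ell_i^*(\gamma)+O(\E).
\end{equation}
We divide $\T$ into disjoint sets $E_X$ such that $u=u_X$ on $E_X$.
They can be chosen as finite unions of arcs, because
$\|WJ^{-1}e_X\|^2$ is a trigonometric polynomial on $\T$.

Suppose first that $\sigma(E_X)\le\frac12$ for all $X$. Arrange the
sets $E_X$ as consecutive arcs of an auxiliary circle and pair
opposite points. This defines a measure preserving involution
$z\mapsto z'$, such that $z$ and $z'$ belong to different sets $E_X$
almost everywhere. We integrate (d) along this pairing. The function
$\max\{\ell(z),\ell(z'),\ell^\circ\}$ does not exceed
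$$\ell^\circ+(\ell(z)-\ell^\circ)^++(\ell(z')-\ell^\circ)^+,$$
which has mean $2\ell^*(\frac12)$. This gives (\ref{goal}) with
$\gamma=\frac12$.

Otherwise some set $E=E_X$ has measure $1-\gamma>\frac12$. Let $C$ and
$G(z')$ be as in Lemma~\ref{LEM1}. Then
\begin{multline*}
\mean{u}_r=2\int_C\int_{G(z')}\big(u_X(z)+u(z')\big)\,d\sigma(z)\,d\sigma(z')\\
+2\int_C\int_{E\setminus G(z')}\big(u_X(z)-u_X(z')\big)\,d\sigma(z)\,d\sigma(z')
+(1-2\gamma)\mean{u_X}_r.
\end{multline*}
Indeed, the right hand side equals
$$2\gamma\int_Eu_X\,d\sigma+\int_Cu\,d\sigma-(1-2\gamma)\int_Cu_X\,d\sigma
+(1-2\gamma)\mean{u_X}_r=\int_Eu_X\,d\sigma+\int_Cu\,d\sigma.$$
For $z'\in C$ we have $u(z')=u_Y(z')$ with $Y\ne X$. We may therefore
estimate the three terms by (d), (c) and (b), respectively. The
constant $\log|c|$ occurs with total weight $\gamma+(1-2\gamma)$, and
Lemma~\ref{LEM1}, applied to each $\ell_i$, yields (\ref{goal}).

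To prove (\ref{key2}) we express $p(z)$ by the columns of $J(z_0)$.
Cramer's rule and (\ref{theta}) give
$$\log\|p(z)\|\preceq\log|c|+\sum_i\log\max\{|z-\zeta_i|,|\zeta_i|\}.$$
Now $\log\max\{|z-\zeta|,|\zeta|\}$ is the mean of
$\log|z-\zeta(1-e^{i\phi})|$ with respect to $\phi$. The mean of the
latter function with respect to $z\in\T$ is
$$\log|1-e^{i\phi}|+\log\max\{r/|1-e^{i\phi}|,|\zeta|\}.$$
Since $\log|1-e^{i\phi}|$ has mean zero, (\ref{key2}) follows.\Done

\section{Re-scaling}\label{S3}

Let $Z$ be a positive, continuous, non-decreasing and unbounded
function of finite lower order $\lambda$. Then $Z$ has {\it P\'olya
peaks} of order $\lambda$, see \cite{DS}: there exist $r_k\to\infty$
and $A_k\to\infty$ such that, with $Z_k=Z(r_k)$,
\begin{equation}\label{peak}
Z(tr_k)\le(1+o(1))\,t^\lambda Z_k\qquad\text{uniformly for }
1/A_k\le t\le8eA_k.
\end{equation}
Diminishing $A_k$, we may assume $A_k\le r_k^{1/4}$. On the scale $r_k$
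a transcendental curve can be replaced by a polynomial one.

\begin{thm}\label{THM3} Let $f$ be a non-degenerate transcendental
curve with $T(r)=O(Z(r))$, suppose $\lambda<\mu<1$, and let
$L_1,\dots,L_q$ be non-zero linear forms. Then there exist polynomial
curves $p_k$ and functions $h_k$, holomorphic on $|z|\le r_k$ with
$h_k(0)=0$, with the following properties, where
$I_k(t)=\mean{\log|W_{p_k}|}_{tr_k}/Z_k$.
\begin{itemize}
\item[(i)] The quantity $\E$ belonging to $p_k$ and $r_k$ is $o(Z_k)$.
\item[(ii)] $\mean{\,\big|\log|L_j(p_k)|-\log|L_j(f)|+\re h_k\big|\,}_{r_k}=o(Z_k)$
for every $j$.
\item[(iii)] $I_k(t)=N_1(tr_k)/Z_k+o(1)$ for every fixed $t>0$.
\item[(iv)] $I_k(t)\le{\rm const}\cdot\max\{1,t\}^\mu$ for all $t>0$ and
all large $k$.
\end{itemize}
\end{thm}

\Proof We may assume $\|f(0)\|=1$, and fix $|z_0|\le1$ such that $W_f$
and all $L_j(f)$ are non-zero at $z_0$. Set $R=8A_kr_k$. Let $h_k$ be
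the holomorphic function in $|z|<R$ with $h_k(0)=0$ whose real part
has boundary values $\log\|f\|-T(R)$, and set $F=e^{-h_k}f$. If $\nu$
is the Riesz measure of $\log\|f\|$, the Poisson--Jensen formula gives
$$\log\|F(z)\|=\int_{|\zeta|<R}\log
\Big|\frac{1-z/\zeta}{1-z\bar\zeta/R^2}\Big|\,d\nu(\zeta).$$
The mass $\nu(s)$ of the disc $|\zeta|\le s$ satisfies
$T(s)=\int_0^s\nu(x)\,dx/x$ and $\nu(s)\le T(es)$. Splitting the
integral at $|\zeta|=s$ and integrating by parts we obtain
\begin{equation}\label{growth}
\log\|F(z)\|\le T(2s)+\frac{3s}RT(eR)+s\int_s^R\frac{T(ex)}{x^2}\,dx
\qquad(|z|\le s\le R/2).
\end{equation}
By (\ref{peak}) we have $T(ex)=O(Z_k\max\{1,x/r_k\}^\lambda)$ for
$x\le R$. Since $\lambda<1$, this implies
\begin{equation}\label{growth2}
\log\|F(z)\|\le{\rm const}\cdot t^\lambda Z_k
\qquad(|z|\le tr_k,\ 1\le t\le4A_k).
\end{equation}

For $s=2$ the right hand side of (\ref{growth}) is $o(Z_k)$, by
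dominated convergence. Hence $-\re h_k\le o(Z_k)$ on $|z|\le2$. By the
Borel--Carath\'eodory inequality, $h_k$ and its first $n$ derivatives
are $o(Z_k)$ at $z_0$. By Leibniz' rule, $J_F$ is the product of
$e^{-h_k}J_f$ and a unipotent triangular matrix whose entries are
polynomials in these derivatives. Thus
\begin{equation}\label{base}
\|J_F(z_0)^{\pm1}\|\le e^{o(Z_k)}\qquad{\rm and}\qquad
|L_j(F(z_0))|\ge e^{-o(Z_k)}.
\end{equation}

Let $p_k$ be the Taylor polynomial of $F$ of degree
$M=\lceil A_k^\mu Z_k\rceil$. From (\ref{growth2}) with $t=4A_k$ we get
$\|F-p_k\|\le2^{-M}e^{o(M)}$ on $|z|\le2A_kr_k$. For large $k$,
Cauchy's estimate then shows that
\begin{equation}\label{close}
\|J_F-J_{p_k}\|,\quad|W_F-W_{p_k}|,\quad|L_j(F)-L_j(p_k)|\ \le\ e^{-M/2}
\qquad(|z|\le A_kr_k).
\end{equation}
So (\ref{base}) also holds for $p_k$; in particular
$W_{p_k}\not\equiv0$. Together with $\log r_k=o(Z_k)$ and
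$M/\sqrt{r_k}=o(Z_k)$ this proves (i).

We now use a standard estimate: if $g$ is holomorphic and $|g|\le e^b$
on $|z|\le4s$, and if $|g(z_0)|\ge e^{-b}$ and $|z_0|\le s$, then
$\mean{\log^2|g|}_s=O(b^2)$. It follows from the Riesz representation
of the non-negative superharmonic function $b-\log|g|$, because the
$L^2$-norms of the Poisson and Green kernels on $|z|=s$ are bounded by
an absolute multiple of their values at $z_0$.

Fix $t>0$, and let $(g,\tilde g)$ be one of the pairs $(W_F,W_{p_k})$
and $(L_j(F),L_j(p_k))$. The function
$\xi=-\log\min\{|g|,|\tilde g|\}$ then satisfies
$\mean{\xi^2}_{tr_k}=O(Z_k^2)$, while (\ref{close}) gives
$$\big|\log|g|-\log|\tilde g|\big|\le\log(1+e^{\xi-M/2})
\le\log2+\frac{\xi^2}{2M}.$$
The mean of the right hand side over $|z|=tr_k$ is $o(Z_k)$. This
proves (ii). It also proves (iii), since $W_F=e^{-(n+1)h_k}W_f$ and
$\re h_k$ has mean zero.

For $t\le A_k$, assertion (iv) follows from (\ref{growth2}), Cauchy's
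estimate and (\ref{close}). For $t>A_k$ the degree bound gives
$$I_k(t)\le I_k(A_k)+\frac{(n+1)M}{Z_k}\log\frac t{A_k}
\le{\rm const}\cdot A_k^\mu\Big(1+\log\frac t{A_k}\Big),$$
which is $O(t^\mu)$.\Done

\begin{cor}\label{COR1} Suppose in addition that
$N_1(tr_k)\le(\kappa t^\lambda+o(1))Z_k$ holds for every fixed $t>0$,
where $\kappa\ge0$. Then for any sequence $\beta_k\in[\frac\pi2,\pi]$,
$$\limsup_{k\to\infty}\int I_k(t)\,dP_{\beta_k}(t)\le\frac\kappa{K(\lambda)}.$$
\end{cor}

\Proof Let $\epsilon>0$. On $t>1$ the density of $P_\beta$ is at most
$(t-1)^{-2}$. By (iv) there is some $t_1$ such that the range $t>t_1$
contributes at most $\epsilon$ for all large $k$. The functions $I_k$
are non-decreasing. So (iii), applied at finitely many points, yields
$I_k(t)\le\kappa t^\lambda+\epsilon$ on $(0,t_1]$ for large $k$. Now
use (\ref{poisson}).\Done

\section{Deficiencies And Ramification}\label{S4}

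We use Cartan's Second Main Theorem \cite{Ca,GH} in the form
\begin{equation}\label{smt}
\sum_{j=1}^qm(r,H_j)+N_1(r)\le(n+1)T(r)+O\big(\log(rT(2r))\big).
\end{equation}
It holds for all large $r$ without an exceptional set, since the lemma
on the logarithmic derivative is applied with the radii $r$ and $2r$.

\begin{thm}\label{THM4}{\sc [The sharp defect relation]} Let
$f:\C\to\PP^n$ be a non-degenerate transcendental curve of lower order
$\lambda<1$. Then every system of hyperplanes $H_j$ in general
position satisfies
$$\sum_j\delta(H_j,f)\le\begin{cases}n&(0\le\lambda\le\frac12),\\
n+1-\sin\pi\lambda&(\frac12<\lambda<1).\end{cases}$$
The bound is attained for every $n\ge1$ and every $\lambda\in[0,1)$.
\end{thm}

\Proof The curves (\ref{example}) give equality. For the upper bound
it suffices to consider finitely many hyperplanes with
$$\sum_{j=1}^q\delta(H_j,f)=n+\eta,\qquad\eta>0.$$
Then $q\ge n+1$, and $\eta\le1$ by Cartan's defect relation. We re-scale
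at the P\'olya peaks of
$$Z(r)=\eta T(r)+N_1(r).$$
By (\ref{smt}) we have $\eta T(r)\le Z(r)=O(T(2r))$ for large $r$.
Thus $Z$ has lower order $\lambda$, and Theorem~\ref{THM3} applies.

For fixed $t>0$, (\ref{smt}) and the definition of the deficiencies
give
$$N_1(tr_k)\le(1-\eta)T(tr_k)+o(Z_k).$$
We multiply by $\eta$, add $(1-\eta)N_1(tr_k)$ on both sides, and
obtain
$$N_1(tr_k)\le(1-\eta)Z(tr_k)+o(Z_k)\le\big((1-\eta)t^\lambda+o(1)\big)Z_k.$$
This is the hypothesis of Corollary~\ref{COR1} with $\kappa=1-\eta$.

By general position there is a positive constant such that, at each
point, at most $n$ of the quotients $|L_j(f)|/\|f\|$ are smaller than
this constant. Hence
$$\sum_{j=1}^qm(r,H_j)\le nT(r)-
\Big\langle\min_X\sum_{j\in X}\log|L_j(f)|\Big\rangle_r+O(1).$$
The left hand side is at least $(n+\eta-o(1))T(r)$, so that
$$Z_k\le N_1(r_k)-
\Big\langle\min_X\sum_{j\in X}\log|L_j(f)|\Big\rangle_{r_k}+o(Z_k).$$
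By Theorem~\ref{THM3}\,(ii) we may replace $f$ by $p_k$ here, since
every set $X$ has $n$ elements and $\re h_k$ has mean zero. By (iii)
we may replace $N_1(r_k)$ by $Z_kI_k(1)$. Then (\ref{key}), (i) and
Corollary~\ref{COR1} yield, for suitable $\beta_k$,
$$1\le\limsup_{k\to\infty}\int I_k(t)\,dP_{\beta_k}(t)
\le\frac{1-\eta}{K(\lambda)}.$$
Thus $\eta\le1-K(\lambda)$. For $\lambda>\frac12$ this is the
assertion, and for $\lambda\le\frac12$ it shows that $\eta>0$ is
impossible.\Done

\begin{cor}\label{COR2} A non-degenerate transcendental curve with
deficiency sum $n+\eta$, $0<\eta\le1$, has lower order at least
$\frac12+\frac1\pi\arccos(1-\eta)$.
\end{cor}

\Remark Theorem~\ref{THM4} applies to transcendental $n$-valued
algebroid functions $w$, defined by $f_0+f_1w+\dots+f_nw^n=0$ with
linearly independent coefficients. The values $a\in\C\cup\{\infty\}$
correspond to the forms $\sum_ja^jx_j$ and $x_n$, which are in general
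position.

\begin{thm}\label{THM5} Every non-degenerate transcendental curve of
lower order $\lambda<1$ satisfies
$$\limsup_{r\to\infty}\frac{N_1(r)}{T(r)}\ge
\frac{\Gamma(1-\lambda/2)^2}{\Gamma(1-\lambda)}.$$
\end{thm}

\Proof We may assume that the upper limit $\kappa$ is finite. Apply
Theorem~\ref{THM3} with $Z=T$ and the coordinate forms. From (i), (ii)
and (\ref{key2}) we get
$$1\le\frac1{2\pi}\int_0^{2\pi}I_k\big(|1-e^{i\phi}|^{-1}\big)\,d\phi+o(1).$$
By (iii) and (\ref{peak}) we have
$\limsup_kI_k(t)\le\kappa t^\lambda$, and (iv) provides an integrable
majorant. Fatou's lemma gives
$$1\le\frac\kappa{2\pi}\int_0^{2\pi}|1-e^{i\phi}|^{-\lambda}\,d\phi
=\kappa\,\frac{\Gamma(1-\lambda)}{\Gamma(1-\lambda/2)^2},$$
as required.\Done

\Remark For curves of order zero this is due to Eremenko and
Zhang~\cite{EZ1}; for $n=1$ and small order see also Shea~\cite{Sh}.
The bound is sharp for $\lambda=0$. As $\lambda\to1$ it is
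asymptotic to $\sin\pi\lambda$, the value attained by (\ref{example}).
We do not claim that it is sharp for $0<\lambda<1$.

\section{The Lemma On The Circle}\label{S5}

It remains to prove Lemma~\ref{LEM1}. For $\zeta=0$ it is an identity,
so let $\zeta\ne0$.

\medskip\noindent{\sc Level sets.} For $0\le a\le1$ let $B_a$ be the
closed arc of measure $a$ with midpoint $r\zeta/|\zeta|$. At its end
points $\ell$ takes the value
$Q(a)=\frac12\log(r^2+|\zeta|^2-2r|\zeta|\cos\pi a)$. We have
$Q(\frac12)=\ell^\circ$ and
\begin{equation}\label{weight}
dQ(a)=\rho(a)\sin\pi a\,da,\qquad\text{with $\rho$ positive and decreasing.}
\end{equation}
We consider the Lipschitz functions
$$x(a)=\sigma(C\cap B_a),\quad y(a)=\sigma(E\cap B_a)=a-x,\quad
w(a)=\sigma(C\setminus B_a)=\gamma-x,$$
and set $h(a,z')=\sigma(G(z')\cap B_a)$. Because of
$$\max\{\ell(z),\ell(z'),\ell^\circ\}=\ell(z')+(\ell(z)-\ell(z'))^+
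+\big(\ell^\circ-\max\{\ell(z),\ell(z')\}\big)^+,$$
the left hand side in Lemma~\ref{LEM1} equals
$$\int_C\ell\,d\sigma+(1-2\gamma)\mean{\ell}_r+\int_0^12x(1-\gamma-y)\,dQ
+\int_0^{1/2}V\,dQ,$$
where $V(a)=2\int_{C\cap B_a}h(a,z')\,d\sigma(z')$. Also
$$\int_C\ell\,d\sigma=\gamma\mean{\ell}_r+\int_0^1(\gamma a-x)\,dQ,$$
$$\ell^*(\gamma)=(1-\gamma)\mean{\ell}_r+\int_0^1(\min\{a,\gamma\}-\gamma a)\,dQ.$$
All integrands are $O(a)$ as $a\to0$, so the integrals converge even
if $|\zeta|=r$. After subtraction the lemma takes the form
\begin{equation}\label{reduced}
\int_0^{1/2}V\,dQ\le\int_0^1S\,dQ,
\end{equation}
where
\begin{equation}\label{S}
S=\min\{y,w\}-2yw=\min\{y,w\}\,\big(2x+1-2\max\{a,\gamma\}\big).
\end{equation}

\medskip\noindent{\sc The levels $a>\frac12$.} Only here can $S$ be
negative. Set $\alpha=x(\frac12)$ and $\tau=w(\frac12)=\gamma-\alpha$,
and let $v(a)=w(a)-\tau\ge0$ for $a\le\frac12$. Define
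$$\Phi(t)=\min\{t^+,\tau\}\,\big(1-2\max\{t+\alpha,\gamma\}\big)^+.$$
At the level $a=1-t$, $0\le t\le\frac12$, we have $w\le\min\{t,\tau\}$,
and therefore
$$S(1-t)=-w(1-2t-2\gamma+2w)\ge-\Phi(t).$$
For $a\le\frac12$ we have
$$S(a)\ge2x\min\{y,w\}+\Phi(a-\alpha)+
\begin{cases}0&(a<\gamma),\\(1-2a)v&(a\ge\gamma).\end{cases}$$
This follows from (\ref{S}), since $\min\{y,w\}=y\ge(a-\alpha)^+$ in
the first case, and $\min\{y,w\}=\tau+v$ in the second.

The function $\Phi$ vanishes outside $0\le t\le\frac12-\alpha$, and on
this interval $Q'(1-t)\le Q'(t+\alpha)$ by (\ref{weight}). So the
term $\Phi(a-\alpha)$ compensates for the levels $a>\frac12$. Hence
(\ref{reduced}) will follow from
\begin{equation}\label{reduced2}
\int_0^{1/2}Y\,dQ\le\int_\gamma^{1/2}(1-2a)v\,dQ,
\end{equation}
where
$$Y(a)=V-2x\min\{y,w\}=2\int_{C\cap B_a}\big(h(a,z')-\min\{y,w\}\big)\,d\sigma(z').$$

\medskip\noindent{\sc The levels $a\le\frac12$.} A point
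$z'\in C\cap B_a$ divides $E\cap B_a$ into two parts, of measures
$y_1$ and $y_2$, say. By the definition of $G(z')$,
$$h(a,z')\le(y_1-d)^++(y_2-d)^+.$$
If both terms are positive, their sum is $y-2d=w+a-\frac12\le w$. Thus
\begin{equation}\label{h}
h\le(y-d)^+\qquad{\rm and}\qquad h\le\max\{w,\ y_1-d,\ y_2-d\}.
\end{equation}
In particular $Y(a)\le0$ for $a\le\gamma$, where $\min\{y,w\}=y$.

We pair the remaining levels by reflection in the midpoint $\gamma+d$
of $[\gamma,\frac12]$. Let
$$a=\gamma+d-b\qquad{\rm and}\qquad a^*=\gamma+d+b\qquad(0\le b\le d).$$
From now on $x$, $w$ and $v$ without argument are taken at $a$. Since
$y(a)-d=w-b$, the first inequality in (\ref{h}) gives
\begin{equation}\label{Y1}
Y(a)\le-2x\min\{v,b\}.
\end{equation}
In the same way it gives $h(a^*,z')-w(a^*)\le b$ for $z'\in C\cap B_{a^*}$.

For such a point $z'$ let $t$ be the least number in $[a,a^*]$ with
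$z'\in B_t$. Each of the two parts of $B_{a^*}$ cut off by $z'$ lies in
the union of $B_t$ and an arc of measure $(a^*-t)/2$. At the level
$a^*$ we therefore have
$$y_j-d\le y(t)+\frac{a^*-t}2-d=w(t)+\frac{t-a}2\qquad(j=1,2).$$
Combining this with the second inequality in (\ref{h}), the bound $b$
just obtained, and $w(a^*)\ge\tau$, we find
$$h(a^*,z')-w(a^*)\le\min\{v(t),b\}+\frac{t-a}2.$$
The points with $t=a$ have measure $x$, and the others are distributed
over $(a,a^*]$ according to $-dv(t)$. Moreover,
$$2\int_a^{a^*}\min\{v(t),b\}\,(-dv(t))\le2\int_0^v\min\{s,b\}\,ds
\le v\min\{v,2b\},$$
and $\int_a^{a^*}(t-a)(-dv(t))\le\int_a^{a^*}v(t)\,dt$. It follows that
\begin{equation}\label{Y2}
Y(a^*)\le2x\min\{v,b\}+v\min\{v,2b\}+\int_a^{a^*}v(t)\,dt.
\end{equation}

By (\ref{weight}) we have $Q'(a^*)\le\rho(t)$ for all $t\le a^*$. We
integrate (\ref{Y1}) and (\ref{Y2}), change the order of integration in
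the last term, and obtain, with $s=\sin\pi a$,
\begin{multline*}
\int_0^{1/2}Y\,dQ\le\int_\gamma^{\gamma+d}
\big(2x(1-s)+\min\{v,2b\}\big)\,v\rho\,da\\
+\int_\gamma^{1/2}\min\{a-\gamma,\tfrac12-a\}\,v\rho\,da.
\end{multline*}
To prove (\ref{reduced2}) we check that the total coefficient of
$v\rho$ is at most $(1-2a)s$.

For $a\ge\gamma+d$ the coefficient is $\frac12-a$. Here
$a\ge\frac14$, hence $s\ge\frac12$, which is what we need.

For $\gamma\le a\le\gamma+d$ the coefficient is $2x(1-s)+\xi$, where
$\xi=\min\{v,2b\}+a-\gamma\ge0$. From $v\le\gamma-x$ we get
$\xi\le a-x$, and from $2b=\gamma+\frac12-2a$ we get
$\xi\le\frac12-a$. The coefficient is thus at most
$2(a-\xi)(1-s)+\xi$, and it remains to verify
$$\xi(2s-1)\le s-2a\qquad\big(0\le\xi\le\min\{a,\tfrac12-a\}\big).$$
By linearity only the end points matter. For $\xi=0$ this is
$\sin\pi a\ge2a$. For $\xi=a\le\frac14$ it reads $a\le(1-2a)s$, which
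follows from $s\ge2a$. For $\xi=\frac12-a\le\frac14$ it reads
$(1-2\xi)(1-\cos\pi\xi)\le\xi$, and indeed
$$(1-2\xi)(1-\cos\pi\xi)\le\frac{\pi^2}2\,\xi^2(1-2\xi)\le\frac{\pi^2}{16}\,\xi.$$
This proves (\ref{reduced2}), and with it Lemma~\ref{LEM1}.\Done

\end{document}
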